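\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\usepackage[noadjust]{cite}
\usepackage[centering]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathsf S}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}

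\title[An explicit range for approximation on self-similar sets]{Hausdorff dimension of $\tau$-approximable numbers in self-similar sets: an explicit range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\R$ be a self-similar set of dimension $\delta>0$ satisfying the open set condition, and let $W(\tau)$ be the set of $x\in\R$ for which $|qx-p|<q^{-\tau}$ has infinitely many solutions. He and Liao showed that
\[
\hdim(K\cap W(\tau))=\delta+\frac{2}{1+\tau}-1
\]
for $\tau$ in an unspecified right neighborhood of $1$ depending on $K$. We prove this formula for all
\[
1<\tau<\frac{9+2\delta^2}{9-2\delta^2}.
\]
It follows from a zero--infinity law for Hausdorff measure, valid for every non-increasing approximation function. For the middle-third Cantor set, we obtain the formula conjectured by Bugeaud and Durand for $1<\tau\le1.194$.
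\end{abstract}
\maketitle

\section{Introduction}

Given a non-increasing function $\psi:\N\to(0,\infty)$, put
\[
W(\psi):=\{x\in\R:|qx-p|<\psi(q)\text{ for infinitely many }(p,q)\in\Z\times\N\}.
\]
When $\psi(q)=q^{-\tau}$, this set is denoted by $W(\tau)$. Dirichlet's theorem gives $W(1)=\R$. For $0<s<1$, Jarn\'ik's theorem \cite{Jarnik}, in its modern form, says that $\cH^s(W(\psi))$ is zero or infinite according as $\sum_q q^{1-s}\psi(q)^s$ converges or diverges. In particular, $\hdim W(\tau)=2/(1+\tau)$ for $\tau>1$.

Mahler \cite{Mahler} asked how well the points of the middle-third Cantor set $K_{1/3}$ can be approximated by rationals. For typical points the answer is now known. After work of Kleinbock, Lindenstrauss and Weiss \cite{KLW}, Simmons and Weiss \cite{SW}, Khalil and Luethi \cite{KL} and others, B\'enard, He and Zhang \cite{BHZ1,BHZ2} extended Khintchine's theorem to self-similar measures.

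Much less is known about Hausdorff dimension. Let $\delta=\log2/\log3$. Levesley, Salp and Velani \cite{LSV} proved that $\hdim(K_{1/3}\cap W(\tau))\ge\delta/(1+\tau)$, and Bugeaud and Durand \cite{BD} conjectured that
\begin{equation}\label{eq:BD}
\hdim(K_{1/3}\cap W(\tau))=\max\left\{\delta+\frac2{1+\tau}-1,\ \frac{\delta}{1+\tau}\right\}
\qquad(\tau>1).
\end{equation}
For a general self-similar set $K\subset\R$ of dimension $\delta$, one is thus led to ask for which $\tau$ we have
\begin{equation}\label{eq:formula}
\hdim(K\cap W(\tau))=s(\tau):=\delta+\frac2{1+\tau}-1.
\end{equation}
Yu \cite{Yu} and Chow, Varj\'u and Yu \cite{CVY} obtained \eqref{eq:formula} in an effective range for sufficiently thick missing-digit sets. Their Fourier-analytic method does not apply to $K_{1/3}$. Under the open set condition, Chen \cite{Chen} proved the upper bound in \eqref{eq:formula} for $\tau$ near $1$; see also \cite{HL1}. The work closest to ours is that of He and Liao \cite{HL2}. They proved that $\cH^{s(\tau)}(K\cap W(\tau))=\infty$ and that \eqref{eq:formula} holds for $1<\tau<1+\varepsilon_K$, together with the analogue in $\R^d$. Their $\varepsilon_K$ comes from the exponent in the effective equidistribution theorem of \cite{BHZ2}. It depends on the iterated function system, and no numerical value is given, even for $K_{1/3}$.

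On the line, we replace $\varepsilon_K$ by an explicit function of the dimension.

\begin{theorem}\label{t:main}
Let $K\subset\R$ be a self-similar set of dimension $\delta>0$ satisfying the open set condition. If
\[
1<\tau<\frac{9+2\delta^2}{9-2\delta^2},
\]
then $\cH^{s(\tau)}(K\cap W(\tau))=\infty$ and $\hdim(K\cap W(\tau))=s(\tau)$. Both conclusions also hold for the set of points of $K$ with irrationality exponent exactly $1+\tau$.
\end{theorem}

For $K_{1/3}$ the upper limit is $1.1940\ldots$, so \eqref{eq:BD} holds for $1<\tau\le1.194$. Theorem~\ref{t:main} is a consequence of the following version of Jarn\'ik's theorem on $K$.

\begin{theorem}\label{t:jarnik}
Let $K$ be as in Theorem~\ref{t:main}, and let $0<\alpha<2\delta^2/9$. For every non-increasing $\psi:\N\to(0,\infty)$,
\[
\cH^{\delta-\alpha}(K\cap W(\psi))=
\begin{cases}
0,&\sum_{q\ge1}q^{\alpha}\psi(q)^{1-\alpha}<\infty,\\[1ex]
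\infty,&\sum_{q\ge1}q^{\alpha}\psi(q)^{1-\alpha}=\infty.
\end{cases}
\]
Equivalently, $\cH^{\delta-\alpha}(K\cap W(\psi))=\cH^{1-\alpha}(W(\psi))$.
\end{theorem}

\begin{remark}
The range has to shrink as $\delta\to0$. Indeed, the lower bound $\delta/(1+\tau)$ of \cite{LSV} holds for all missing-digit sets that allow the digit $0$, and it exceeds $s(\tau)$ when $\tau>1/(1-\delta)$. We do not reach this threshold, which is $2.709\ldots$ for $K_{1/3}$, so the full conjecture \eqref{eq:BD} remains open. Nor do we improve the result of \cite{HL2} for $d\ge2$.
\end{remark}

\subsection{New ingredients}

The main task is to count the rationals of height about $Q$ within distance $1/T$ of $K$. Their $1/T$-neighborhood should have measure $\asymp Q^2/T$ for the natural measure on $K$. We prove this whenever $Q^2/T\ge T^{-2\delta^2/9+\varepsilon}$ and $T\ge Q^2$. The proof uses neither the equidistribution theorem of \cite{BHZ1,BHZ2}, nor a projection theorem, nor a spectral gap.

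We split the counting function into dyadic frequency ranges. For frequencies of size $T$, put $M=T^{1/3}$ and cut $K$ into about $M^{2\delta}$ branches of length $M^{-2}$. Each branch determines a planar lattice, and these lattices are essentially $1/M$-separated. The contribution of a branch is an average along a horocycle through its lattice.

The key point is that this average can be large for only very few lattices. If there is no cancellation, the contributions of the subintervals of the branch point in the same direction at most scales. Perturbing the lattice shifts their phases by the values of a quadratic polynomial, so three aligned subintervals pin the perturbation down. Roughly speaking, after a proportion $B^{-\delta}$ of each branch is discarded, only $B^3$ lattices can fail to give cancellation. Taking $B^3$ just below $M^{2\delta}$ leaves an error of about $M^{-2\delta^2/3}=T^{-2\delta^2/9}$.

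This argument borrows from several sources. Counting exceptional parameters scale by scale is the idea of Erd\H{o}s \cite{Erdos} and Kahane \cite{Kahane}, and the use of a slowly varying majorant is modeled on Dolgopyat's method \cite{Dolgopyat}. The exponent $3$ was suggested by decoupling for Cantor sets on the parabola \cite{Chang}. The separation estimate adapts Kaufman's counting of pairs \cite{Kaufman}, and the passage from branches to lattices follows \cite{SW,KL}. In the final step, we remove bad branches and apply mass transference as He and Liao do in \cite{HL2}.

\subsection{Notation}

The diameter of a set $E$ is $|E|$. A fraction $p/q$ is always in lowest terms, with $q\ge1$. The symbols $\ll$, $\asymp$ and $O(\cdot)$ have their usual meaning, and subscripts record additional dependence of the constants. The Fourier transform is $\widehat\varphi(\xi)=\int\varphi(x)e^{-ix\xi}\,dx$.

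\subsection{Organization of the paper}

Section~\ref{s:prelim} collects standard facts. The large value estimate is proved in Section~\ref{s:large}, and the separation estimate in Section~\ref{s:sep}. They are combined in Section~\ref{s:count} to count rationals near each branch. The two theorems are deduced in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

\subsection{Self-similar sets}

Let $K$ be the attractor of a finite family of maps $\phi_i(x)=\rho_ix+t_i$, $i\in\Lambda$, with $0<|\rho_i|<1$. We assume the open set condition and $\delta:=\hdim K>0$. By \cite{Hutchinson}, the normalized restriction $\mu$ of $\cH^\delta$ to $K$ satisfies
\[
\mu(B(x,r))\asymp r^\delta\qquad(x\in K,\ 0<r\le|K|).
\]
Let $\Lambda^*$ be the set of finite words, including the empty word. For $w\in\Lambda^*$, let $\phi_w$ be the corresponding composition and $\rho_w$ its signed ratio. Put $K_w:=\phi_w(K)$ and $\mu_w:=(\phi_w)_*\mu$. Then $\mu(K_w)=|\rho_w|^\delta$, and $\mu(K_w\cap E)=\mu(K_w)\mu_w(E)$ for Borel sets $E$.

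For $0<\rho\le|K|$, let $\cC(\rho)$ be the set of non-empty words $\omega$ with $|K_\omega|<\rho\le|K_{\omega^-}|$, where $\omega^-$ is $\omega$ without its last letter. The branches $K_\omega$, $\omega\in\cC(\rho)$, have diameter $\asymp\rho$, cover $K$, and overlap in $\mu$-null sets. Consequently, an interval of length $r\gg\rho$ meets $O((r/\rho)^\delta)$ of them.

\subsection{Neighborhoods of rationals}

For positive $Q,T,r,Z$, define
\[
A(Q,T):=\bigcup_{p/q:\ Q\le q<2Q}B\Big(\frac pq,\frac1T\Big),
\qquad
\cX(r,Z):=\bigcup_{p/q:\ q^2\le1/r}B\Big(\frac pq,\frac1{Zq^2}\Big).
\]

\begin{lemma}\label{l:trivial}
If $U$ is an interval of length $r\gg Q^{-2}$, then
\[
\mu(U\cap A(Q,T))\ll r^\delta(Q^2/T)^\delta.
\]
\end{lemma}

\begin{proof}
We may assume that $T\ge Q^2$. Cover $K\cap U$ by $O((rQ^2)^\delta)$ intervals of length $Q^{-2}$. The centers of the balls in $A(Q,T)$ are $(2Q)^{-2}$-separated, so each interval meets $O(1)$ balls. Each ball has measure $O(T^{-\delta})$.
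\end{proof}

Summing over dyadic ranges of $q$, we get
\begin{equation}\label{eq:X}
\mu(\cX(r,Z))\ll Z^{-\delta}\log(2+1/r).
\end{equation}

\subsection{Hausdorff measure and content}

Write $\cH^s_\infty$ for Hausdorff content. If a measure $\lambda$ satisfies $\lambda(U)\le C|U|^s$ for all intervals $U$, then $\cH_\infty^s(E)\ge\lambda(E)/C$ for every Borel set $E$. We also need the following special case of a mass transference principle of He.

\begin{theorem}[{\cite[Corollary 2.6]{He}}]\label{t:MTP}
Let $0<s\le\delta$, and let $(E_N)$ be a sequence of open sets. Suppose there is $c>0$ such that
\[
\limsup_{N\to\infty}\cH^s_\infty(K\cap B\cap E_N)\ge c\,\mu(B)
\]
for every ball $B$ centered on $K$. Then $\cH^s(K\cap\limsup_NE_N)=\cH^s(K)$.
\end{theorem}

\section{Large values of horocycle averages}\label{s:large}

Let $G=\SL_2(\R)$, $\Gamma=\SL_2(\Z)$ and $X=G/\Gamma$, with Haar probability measure $m_X$. Functions on $X$ are viewed as right $\Gamma$-invariant functions on $G$. Fix a right-invariant Riemannian distance $\dist$ on $G$, and put
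\[
a(t)=\begin{pmatrix}t^{1/2}&0\\0&t^{-1/2}\end{pmatrix},
\qquad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.
\]
We identify a real polynomial $P$ of degree at most $2$ with the element
\[
\begin{pmatrix}-P'(0)/2&P(0)\\-P''(0)/2&P'(0)/2\end{pmatrix}
\]
of the Lie algebra of $G$. Matrix multiplication shows that
\begin{equation}\label{eq:Ad}
\big(\Ad(a(t)u(y))P\big)(x)=tP(y+x/t).
\end{equation}
Let $\partial_Pf(z):=\frac{d}{ds}f(\exp(sP)z)|_{s=0}$. Thus $\partial_1$ is the derivative along $u(s)$.

Our test functions take values in the complex Hilbert space $\ell^2$ of sequences $e=(e_j)_{j\ge0}$. Define an operator $\sS$ by $(\sS e)_j=\frac54ie_j+e_{j+1}$. The shift has norm $1$, so $\|\sS\|\le3$ and
\begin{equation}\label{eq:S}
\|t\sS e-t'e\|\ge\tfrac14|t|\,\|e\|\qquad(t,t'\in\R).
\end{equation}

\begin{definition}
A pair of bounded $C^1$ functions $f:X\to\ell^2$ and $g:X\to(0,\infty)$ is \emph{$(C_0,N)$-admissible} if
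\[
\partial_1f=\sS f,\qquad\|f\|\le g,\qquad|\partial_1g|\le C_0g,
\]
and $\|\partial_Pf\|+|\partial_Pg|\le C_0Ng$ for $P=x$ and $P=x^2$.

A finite family $(z_\omega)_{\omega\in\Omega}$ in $G$ has \emph{multiplicity at most $D$ at scale $1/M$} if, for each $\omega$, at most $D$ pairs $(\omega',\gamma)\in\Omega\times\Gamma$ satisfy $\dist(z_{\omega'}\gamma,z_\omega)\le1/M$.
\end{definition}

\begin{proposition}\label{p:large}
Given $C_0\ge1$ and $0<\varepsilon<1/2$, there is $\kappa>0$ such that the following holds for all large $M$. Let $\nu$ be a probability measure on $[0,1)$ with
\[
C_0^{-1}r^\delta\le\nu(B(y,r))\le C_0r^\delta\qquad(y\in\operatorname{supp}\nu,\ 0<r\le1).
\]
Let $(f,g)$ be $(C_0,M^\varepsilon)$-admissible, and set
\[
F(z):=\int f(a(M)u(y)z)\,d\nu(y),\qquad L(z):=\int g(a(M)u(y)z)\,d\nu(y).
\]
If $(z_\omega)_{\omega\in\Omega}$ has multiplicity at most $D$ at scale $1/M$, then, for every $B\ge1$,
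\[
\sum_{\omega}\|F(z_\omega)\|\ll M^{-\kappa}\sum_{\omega}L(z_\omega)+M^{2\varepsilon}B^{-\delta}\|g\|_\infty\#\Omega+M^{7\varepsilon}B^3D\int g\,dm_X.
\]
All constants depend only on $\delta$, $C_0$ and $\varepsilon$.
\end{proposition}

The proof uses an integer $b\ge4$, to be chosen large. In the rest of this section, implied constants without a subscript depend only on $\delta$ and $C_0$. In particular, they do not depend on $b$.

\subsection{A slowly varying majorant}

Let $m$ be the largest integer with $b^m\le M^{1-\varepsilon}$. Consider the tree of $b$-adic intervals $I=[x_I,x_I+b^{-j})$ with $0\le j\le m$ and $\nu(I)>0$. Its root is $I_0=[0,1)$, and each vertex has $O(b^\delta)$ children. Each leaf $I$ satisfies $\nu(I)\ll b^{-\delta m}$ and
\begin{equation}\label{eq:leaf}
M^\varepsilon\le M|I|<bM^\varepsilon.
\end{equation}

Define $F_I$ and $L_I$ like $F$ and $L$, but integrating only over $I$. For a leaf put $H_I:=L_I$. For the other vertices, define recursively
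\[
\Sigma_I:=\sum_{J\text{ child of }I}H_J,\qquad H_I:=\tfrac12\|F_I\|+\tfrac12\Sigma_I.
\]
By induction, $\|F_I\|\le H_I$ and $H_I>0$ for all $I$, and $H_I\le\Sigma_I\le2H_I$ if $I$ is not a leaf. For a polynomial $P$ of degree at most $2$, let
\[
\|P\|_I:=M\sup_I|P|,\qquad[P]_I:=M|I|\sup_I|P'|.
\]
Then $[P]_I\ll\|P\|_I$. If $J$ is a child of $I$, then
\begin{equation}\label{eq:norms}
[P]_J\le[P]_I/b,\qquad\|P\|_J\le\|P\|_I\ll b^2\|P\|_J,\qquad\|P\|_I\le\|P\|_J+[P]_I.
\end{equation}

\begin{lemma}\label{l:taylor}
If $\|P\|_I\le1$ and $z'=\exp(P)z$, then
\begin{align}
H_I(z')&=e^{O(\|P\|_I)}H_I(z),\label{eq:H}\\
F_I(z')&=F_I(z)+MP(x_I)\sS F_I(z)+O\big(([P]_I+\|P\|_I^2)H_I(z)\big).\label{eq:F}
\end{align}
\end{lemma}

\begin{proof}
Put $R_I:=\partial_PF_I-MP(x_I)\sS F_I$. We claim that, for some $C_1=C_1(C_0)\ge12$,
\begin{equation}\label{eq:deriv}
\|R_I\|\le C_1[P]_IH_I,\qquad|\partial_PH_I|\le C_1(\|P\|_I+[P]_I)H_I.
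\end{equation}
The function $H_I$ is locally Lipschitz, and the second inequality is meant almost everywhere along each curve $s\mapsto\exp(sP)z$.

By \eqref{eq:Ad}, applying $\partial_P$ to $F_I$ or $L_I$ amounts to applying
\[
MP(y)\partial_1+P'(y)\partial_x+\frac{P''}{2M}\partial_{x^2}
\]
to $f$ or $g$ under the integral. If $I$ is a leaf and $y\in I$, then \eqref{eq:leaf} gives
\[
M|P(y)-P(x_I)|+M^\varepsilon|P'(y)|+M^{\varepsilon-1}|P''|\ll[P]_I.
\]
Hence \eqref{eq:deriv} holds for leaves, by admissibility.

Suppose that it holds for the children $J$ of $I$. Since
\[
R_I=\sum_J\big(R_J+M(P(x_J)-P(x_I))\sS F_J\big),
\]
we have $\|R_I\|\le(C_1/b+3)[P]_I\Sigma_I\le C_1[P]_IH_I$. It follows that
\[
\big|\partial_P\|F_I\|\big|\le3\|P\|_I\|F_I\|+C_1[P]_IH_I.
\]
Also $|\partial_P\Sigma_I|\le C_1(\|P\|_I+[P]_I/b)\Sigma_I$. Averaging these two bounds proves the claim for $I$.

Integrating \eqref{eq:deriv} along $\exp(sP)z$, $0\le s\le1$, gives \eqref{eq:H}. It also shows that $F_I$ varies by $O(\|P\|_IH_I(z))$ on this curve. Integrating $\partial_PF_I=MP(x_I)\sS F_I+R_I$ now gives \eqref{eq:F}.
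\end{proof}

\subsection{Rigidity}

Put $h_I:=a(1/|I|)u(x_I)$, and define a right-invariant distance on $G$ by
\[
\dist_I(z,z'):=M|I|\dist(h_Iz,h_Iz').
\]
By \eqref{eq:Ad}, $\Ad(h_I)P$ has norm $\asymp\|P\|_I/(M|I|)$, and $M|I|\ge1$. So if $\dist_I(z,z')$ is small, then $z'=\exp(P)z$ with $\|P\|_I\asymp\dist_I(z,z')$. Conversely, $\dist_I(z,\exp(P)z)\asymp\|P\|_I$ when $\|P\|_I$ is small. A $\dist_I$-ball of small radius $t$ has Haar measure $\asymp(t/(M|I|))^3$.

Let $k_0$ be a large integer and $\eta>0$ a small number. Put $\theta:=4^{-1/\varepsilon}/b$ and $\zeta:=\theta\eta^4$. For a point $z\in G$ and a vertex $I$ that is not a leaf, we say that
\begin{itemize}
\item a child $J$ of $I$ is \emph{heavy} at $z$ if $H_J(z)\ge\theta\Sigma_I(z)$, and \emph{light} otherwise;
\item $I$ is \emph{branching} at $z$ if it has more than $2k_0$ heavy children;
\item $I$ is \emph{aligned} at $z$ if $\|F_I(z)\|\ge(1-\zeta)\Sigma_I(z)$;
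\item $I$ is \emph{rigid} at $z$ if it is both branching and aligned.
\end{itemize}

\begin{lemma}\label{l:rigid}
Suppose that $k_0$ is large enough in terms of $C_0$, and that $\eta$ is small enough in terms of $C_0$ and $b$. Let $J$ be a child of $I$, and let $E\subset G$ have $\dist_J$-diameter at most $\eta$. Then $E$ is a union of $O(b^3)$ sets of $\dist_I$-diameter at most $\eta$. If $I$ is rigid at every point of $E$, then $O(1)$ sets suffice.
\end{lemma}

\begin{proof}
Take a maximal $\eta/2$-separated subset of $E$ for $\dist_I$. The $\dist_I$-balls of radius $\eta/4$ about its points are disjoint and lie in a $\dist_J$-ball of radius $O(\eta)$. Comparing volumes gives the first assertion. By the same argument, the second will follow once we show that $E$ has $\dist_I$-diameter $O(\eta)$.

Let $z,z'\in E$ and write $z'=\exp(P)z$ with $\|P\|_J\ll\eta$. By \eqref{eq:norms}, $\|P\|_I\ll b^2\eta$, and it is enough to prove that $[P]_I\le\eta$.

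Choose children $J_1,J_2,J_3$ that are heavy at $z$ and whose left endpoints satisfy $x_{i+1}-x_i\ge k_0|J|$. Let $e$ and $e'$ be the unit vectors in the directions of $F_I(z)$ and $F_I(z')$. At the point $z$, alignment gives
\[
\sum_{J'\text{ child of }I}\big(H_{J'}-\re\langle F_{J'},e\rangle\big)=\Sigma_I-\|F_I\|\le\zeta\Sigma_I,
\]
and every term on the left is nonnegative. Therefore
\[
\Big\|\frac{F_{J_i}(z)}{H_{J_i}(z)}-e\Big\|^2\le2-2\re\Big\langle\frac{F_{J_i}(z)}{H_{J_i}(z)},e\Big\rangle\le\frac{2\zeta}\theta=2\eta^4.
\]
By \eqref{eq:H}, we have $H_{J_i}(z')\ge\theta\Sigma_I(z')/4$. So the same estimate holds at $z'$, with $e'$ and $8\eta^4$.

Write $H_{J_i}(z')=(1+t_i)H_{J_i}(z)$, where $t_i=O_b(\eta)$ is real. Apply \eqref{eq:F} to $J_i$ and divide by $H_{J_i}(z)$. This yields
\[
(1+t_i)e'=e+MP(x_i)\sS e+O([P]_{J_i})+O_b(\eta^2).
\]
In particular $e'-e=O_b(\eta)$, so $t_ie'=t_ie+O_b(\eta^2)$. Subtracting the equations for $i$ and $i+1$ and using \eqref{eq:S}, we find that
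\begin{equation}\label{eq:differences}
M|P(x_{i+1})-P(x_i)|\le O(\Pi)+O_b(\eta^2)\qquad(i=1,2),
\end{equation}
where $\Pi:=M|J|\sup_U|P'|$ and $U:=[x_1,x_3+|J|]$.

Since $P$ is quadratic, $P(x_{i+1})-P(x_i)=(x_{i+1}-x_i)P'(y_i)$, where $y_i$ is the midpoint of $[x_i,x_{i+1}]$. Since $P'$ is affine and $y_2-y_1\ge|U|/3$, we have $\sup_U|P'|\le7\max_i|P'(y_i)|$. Thus \eqref{eq:differences} gives
\[
k_0\Pi\le O(\Pi)+O_b(\eta^2).
\]
For large $k_0$ this forces $\Pi\ll_b\eta^2$. As $|U|\ge|I|/b$, it follows that $[P]_I\ll_b\eta^2$. Hence $[P]_I\le\eta$ when $\eta$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{p:large}}

Fix $k_0$ as in Lemma~\ref{l:rigid}. Below, $C$ denotes constants depending only on $\delta$ and $C_0$. We choose $b$ so large that $C\le b^\varepsilon$ for each of them, so that $C^m\le M^\varepsilon$. We then fix $\eta$ as in Lemma~\ref{l:rigid}. Write $B=b^n$ with $n\ge0$ real.

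Fix $z\in G$. For a leaf $\ell$, let $I_0\supset I_1\supset\dots\supset I_m=\ell$ be the path from the root, and call $I_0,\dots,I_{m-1}$ the ancestors of $\ell$. With all functions evaluated at $z$, put
\[
\pi(\ell):=\prod_{j<m}\frac{H_{I_{j+1}}}{\Sigma_{I_j}}.
\]
This is the law of a random descent through the tree, and
\begin{equation}\label{eq:path}
H_{I_0}\pi(\ell)=L_\ell\prod_{j<m}\frac{H_{I_j}}{\Sigma_{I_j}}\le L_\ell.
\end{equation}
At each step, the descent moves to a light child with conditional probability at most $b\theta$. So the paths with at least $\varepsilon m$ light steps have total probability at most $2^m(b\theta)^{\varepsilon m}\le1/2$. Consequently,
\[
\|F(z)\|\le H_{I_0}\le2\sum_\ell H_{I_0}\pi(\ell),
\]
where the sum is over the leaves whose path has fewer than $\varepsilon m$ light steps. Each such leaf falls under one of three cases.

\medskip\noindent
\textbf{Case I}: at least $\varepsilon m$ ancestors are not aligned. Each of them has $H_I/\Sigma_I\le1-\zeta/2$. By \eqref{eq:path}, these leaves contribute at most
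\[
(1-\zeta/2)^{\varepsilon m}L(z)\le M^{-\kappa}L(z)
\]
for some $\kappa>0$.

\medskip\noindent
\textbf{Case II}: at least $n$ ancestors are not branching. Then, at $n-\varepsilon m$ or more levels, the path goes from a non-branching vertex to one of its at most $2k_0$ heavy children. There are at most $2^m$ choices for this set of levels, and $O(b^\delta)$ choices of a child at every other level. So there are at most $C^mb^{\delta(m-n+\varepsilon m)}$ such leaves. Since $L_\ell\ll b^{-\delta m}\|g\|_\infty$, they contribute $O(M^{2\varepsilon}B^{-\delta}\|g\|_\infty)$.

\medskip\noindent
\textbf{Case III}: fewer than $n+\varepsilon m$ ancestors are not rigid. Here we fix the leaf $\ell$ and vary the point. Let $E_\ell$ be the set of $z\in G$ at which $\ell$ has this property. It is right $\Gamma$-invariant.

Let $z^*\in G$, and consider the points of $E_\ell$ within $\dist_\ell$-distance $\eta/2$ of $z^*$. Split them into at most $2^m$ sets according to which ancestors are rigid. Apply Lemma~\ref{l:rigid} to each set, successively for $I=I_{m-1},\dots,I_0$. We obtain at most
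\[
C^mb^{3(n+\varepsilon m)}\le M^{4\varepsilon}B^3
\]
sets of $\dist_{I_0}$-diameter at most $\eta$. Since $\dist_{I_0}=M\dist$, each contains $z_\omega\gamma$ for at most $D$ pairs $(\omega,\gamma)$. Hence
\[
\#\{(\omega,\gamma):z_\omega\in E_\ell,\ \dist_\ell(z_\omega\gamma,z^*)<\eta/2\}\le M^{4\varepsilon}B^3D.
\]
Multiply by $L_\ell(z^*)$, integrate over $z^*\in X$, and unfold the sum over $\gamma$. This gives
\[
\sum_{\omega:\,z_\omega\in E_\ell}\ \int_{\dist_\ell(z,z_\omega)<\eta/2}L_\ell(z)\,dz\ll M^{4\varepsilon}B^3D\,\nu(\ell)\int g\,dm_X,
\]
where $dz$ is Haar measure on $G$. By \eqref{eq:leaf} and \eqref{eq:H}, the integral on the left is $\gg_bM^{-3\varepsilon}L_\ell(z_\omega)$. Summing over $\ell$, we get
\[
\sum_\omega\ \sum_{\ell:\,z_\omega\in E_\ell}L_\ell(z_\omega)\ll_bM^{7\varepsilon}B^3D\int g\,dm_X.
\]
By \eqref{eq:path}, this bounds the total contribution of Case III. Adding Cases I and II for each $z=z_\omega$ completes the proof.\qed

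\section{Separation of branches}\label{s:sep}

Let $w\in\Lambda^*$, let $M$ be large, and put $r:=|K_w|$ and $\rho:=r/M^2$. Let $\Omega$ be the set of words in $\cC(\rho)$ that begin with $w$, so that $\#\Omega\asymp M^{2\delta}$. For $\omega\in\Omega$, set
\[
x_\omega:=\min K_\omega,\qquad z_\omega:=a(1/\rho)u(x_\omega).
\]
Finally, let $\Omega_0:=\{\omega\in\Omega:K_\omega\subset\cX(r,M)\}$. From now on, implied constants may depend on the iterated function system, but not on $w$ unless this is indicated.

\begin{proposition}\label{p:sep}
For every $D\ge1$, there is a set $\Omega(D)\subset\Omega\setminus\Omega_0$ such that $(z_\omega)_{\omega\in\Omega(D)}$ has multiplicity at most $D$ at scale $1/M$, and
\[
\#\big(\Omega\setminus(\Omega_0\cup\Omega(D))\big)\ll D^{-\delta/2}(\log M)\,\#\Omega.
\]
\end{proposition}

\begin{proof}
Put $Z:=D^{1/2}$. Call $\omega$ \emph{exceptional} if $K_\omega\subset B(p/q,3/(Zq^2))$ for some $p/q$ with $1/(16r)\le q^2\le1/\rho$. Applying Lemma~\ref{l:trivial} to $O(\log M)$ dyadic ranges of $q$, we see that there are $\ll Z^{-\delta}(\log M)\#\Omega$ exceptional words.

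Let $\Omega_1$ be the set of non-exceptional words in $\Omega\setminus\Omega_0$. We will show that the number of triples
\begin{equation}\label{eq:triples}
(\omega,\omega',\gamma)\in\Omega_1\times\Omega_1\times\Gamma\quad\text{with}\quad\dist(z_{\omega'}\gamma,z_\omega)\le1/M
\end{equation}
is $\ll Z(\log M)\#\Omega$. We can then take for $\Omega(D)$ the set of $\omega\in\Omega_1$ that are the first entry of at most $D$ triples.

Consider such a triple. Write $x=x_\omega$, $x'=x_{\omega'}$ and $\gamma=\left(\begin{smallmatrix}a_1&a_2\\c&d\end{smallmatrix}\right)$. The matrix $z_{\omega'}\gamma z_\omega^{-1}$ is within $O(1/M)$ of the identity. So the entries of $u(x')\gamma u(-x)$ satisfy
\begin{gather}
a_1+cx'=1+O(1/M),\qquad d-cx=1+O(1/M),\qquad c=O(M/r),\label{eq:entries}\\
(d-cx)x'-(a_1x-a_2)=O(\rho/M).\label{eq:corner}
\end{gather}
In particular, $\omega$ and $\gamma$ leave only $O(1)$ choices for $\omega'$.

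Let $\lambda$ be the largest number of the form $2^{-j}r$, $j\ge0$, with $|c|\lambda\le1$. Then $r/M\ll\lambda\le r$, so $\lambda\ge\rho$ and $\lambda$ takes $O(\log M)$ values. It remains to show that each value of $\lambda$ accounts for $O(Z\#\Omega)$ triples.

Partition $\R$ into intervals $V=[x_V,x_V+\lambda)$, and put $z_V:=a(1/\lambda)u(x_V)$. Let $x\in V$ and $x'\in V'$. By \eqref{eq:entries}, \eqref{eq:corner} and the choice of $\lambda$, the matrix $h:=z_{V'}\gamma z_V^{-1}$ and its inverse have norm at most a constant $C_1$. For each $V$, fix a shortest non-zero vector of $z_V\Z^2$, say
\[
\bv=z_V\bn=\big(\lambda^{-1/2}(qx_V-p),\ \lambda^{1/2}q\big),\qquad\bn=(-p,q).
\]

\medskip\noindent
\textbf{Case I}: $\|\bv\|\ge C_1^{-1}Z^{-1/2}$. We first check that a pair $(V,V')$ allows only $O(Z)$ matrices $\gamma$. Complete $\bv$ to a basis $\bv,\bv'$ of $z_V\Z^2$ with $\|\bv'\|\ll1/\|\bv\|$. The length of $h\bv$ is comparable to the first minimum of $z_{V'}\Z^2$, so there are $O(1)$ choices for $h\bv$. The vector $h\bv'$ is then determined modulo $\Z h\bv$ and has length $O(1/\|\bv\|)$. This leaves $O(\|\bv\|^{-2})=O(Z)$ choices.

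If $\lambda=r$, there are $O(1)$ pairs $(V,V')$, and hence $O(Z\#\Omega)$ triples. If $\lambda<r$, then $|c|>1/(2\lambda)$. For a given $\gamma$, \eqref{eq:entries} then confines $x$ to an interval of length $O(\lambda/M)$, and $\lambda/M\gg\rho$. There are $O((r/\lambda)^{2\delta})$ pairs $(V,V')$, so the number of triples is
\[
\ll Z\Big(\frac r\lambda\Big)^{2\delta}\Big(\frac\lambda{M\rho}\Big)^\delta
=Z\Big(\frac r\rho\Big)^\delta\Big(\frac r{M\lambda}\Big)^\delta\ll Z\#\Omega.
\]

\medskip\noindent
\textbf{Case II}: $\|\bv\|<C_1^{-1}Z^{-1/2}$. Both $z_V\bn$ and $z_{V'}\gamma\bn$ are then shorter than $Z^{-1/2}$. If $q\ne0$, it follows that
\[
\rho\le\lambda<\frac1{Zq^2},\qquad\Big|x_V-\frac pq\Big|<\frac1{Zq^2},
\]
so $K_\omega\subset B(p/q,3/(Zq^2))$. As $\omega$ is not exceptional, $q^2<1/(16r)$. Writing $\gamma\bn=(-p',q')$, we likewise get $q'^2<1/(16r)$. Hence
\[
|pq'-p'q|\le|q||q'x_{V'}-p'|+|q'||qx_V-p|+|qq'||x_V-x_{V'}|\le\tfrac14+\tfrac14+\tfrac18<1.
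\]
Thus $\gamma\bn=\pm\bn$, which means that, for some $j\in\Z$,
\[
\gamma=\pm\begin{pmatrix}1-jpq&-jp^2\\jq^2&1+jpq\end{pmatrix},\qquad d-cx=\pm\big(1-jq(qx-p)\big).
\]
Note that $\omega$ determines $V$, and hence $\bn$. If $q=0$, then \eqref{eq:corner} gives $j=O(1)$. If $q\ne0$, then $\omega\notin\Omega_0$ implies
\[
|q(qx-p)|\ge1/M-q^2\rho\ge1/(2M),
\]
and \eqref{eq:entries} leaves $O(1)$ values of $j$. So this case accounts for $O(\#\Omega)$ triples.
\end{proof}

\section{Rational counting on branches}\label{s:count}

The aim of this section is the following estimate.

\begin{proposition}\label{p:count}
Let $0<\sigma'<\sigma<2\delta^2/9$. Let $w\in\Lambda^*$, $r:=|K_w|$ and $T\ge Q^2\ge\max\{1,1/r\}$. Then
\begin{equation}\label{eq:upper}
\mu_w(A(Q,T))\ll\frac{Q^2}T+(rT)^{-\sigma}+\mu_w\big(\cX(r,(rQ^2)^{1/3})\big).
\end{equation}
If moreover $T/Q^2\le T^{\sigma'}$, and $Q$ is large enough in terms of $w$, $\sigma$ and $\sigma'$, then
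\begin{equation}\label{eq:sharp}
\mu_w(A(Q,T))\asymp Q^2/T.
\end{equation}
The implied constants are independent of $w$, $Q$ and $T$.
\end{proposition}

Put $\varepsilon:=(2\delta^2/9-\sigma)/2$, and fix an integer $k\ge2+3/\varepsilon$. Fix a non-zero smooth function $\vartheta:\R\to[0,1]$ supported in $[1/2,4]$. Implied constants may depend on $\sigma$ and $\vartheta$. With $w$ and $Q$ fixed, define, for any $T>0$,
\[
\cN_T(\varphi):=\frac T{Q^2}\sum_{p/q}\vartheta(q/Q)^k\int\varphi\big(T(x-p/q)\big)\,d\mu_w(x),
\]
and let $\cN_T^*:=\sup_{0<T'\le T}\cN_{T'}(\one_{[-1,1]})$. The fractions involved are $(4Q)^{-2}$-separated, so $\cN_T^*$ is finite and $\cN^*_{Q^2}\ll1$. Since $\cN_T(\one_{[-2^j,2^j]})\le2^j\cN_T^*$ for $j\ge0$, we have
\begin{equation}\label{eq:tails}
|\cN_T(\varphi)|\ll\cN_T^*\qquad\text{whenever }|\varphi(x)|\ll(1+x^2)^{-1}.
\end{equation}

\subsection{A single frequency range}

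\begin{lemma}\label{l:band}
Let $\varphi$ range over a bounded set of real Schwartz functions whose Fourier transforms are supported in $\{1/2\le|\xi|\le2\}$. There is $\kappa>0$ such that, for every $T\ge1/r$,
\[
|\cN_T(\varphi)|\ll(rT)^{-\kappa}(\cN_T^*+1)+\Big(1+\frac T{Q^2}\Big)\Big((rT)^{-\sigma}+\mu_w\big(\cX(r,(rT)^{1/3})\big)\Big).
\]
\end{lemma}

\begin{proof}
Put $M:=(rT)^{1/3}$, $N:=M^\varepsilon$ and $R:=Q/\sqrt T$. By \eqref{eq:tails}, we may assume that $M$ is large.

We first construct an admissible pair. Define $\Phi=(\Phi_j)_{j\ge0}$ by
\[
\widehat{\Phi_j}(\xi):=\big(i(\xi-5/4)\big)^j\,\widehat\varphi(\xi)\one_{\xi>0}.
\]
Since $|\xi-5/4|\le3/4$ on the support, $\Phi$ is an $\ell^2$-valued Schwartz function, with uniform bounds. It satisfies $\Phi'=\sS\Phi$ and $\varphi=2\re\Phi_0$. For $\bv=(v_1,v_2)$, let $\Theta(\bv):=\vartheta(v_2)/(1+v_1^2)$. Set
\[
f(z):=\sum_\bv\vartheta(v_2)^k\,\Phi(v_1/v_2),\qquad
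g(z):=C\Big(\sum_\bv\Theta(\bv)^k+N^{2-k}(1+R^2)\Big),
\]
where $\bv$ runs over the primitive vectors of $R^{-1}z\Z^2$, and $C$ is a constant large enough that $\|f\|\le g$.

A unimodular planar lattice has $O(1+t^2)$ primitive vectors of length at most $t$, because two non-parallel ones span a triangle of area at least $1/2$. Hence $\sum_\bv\Theta(\bv)^2\ll1+R^2$. On each summand, $\partial_1$ acts as $v_2\,\partial/\partial v_1$, so $\partial_1f=\sS f$ and $|\partial_1g|\ll g$. The derivatives $\partial_x$ and $\partial_{x^2}$ of each summand of $f$ or $g$ are $O(\Theta^{k-1})$, and
\[
\Theta^{k-1}\le N\Theta^k+N^{3-k}\Theta^2.
\]
Thus $(f,g)$ is $(C_0,N)$-admissible for a uniform $C_0$. Note that $N^{2-k}\le M^{-3}$. Using Siegel's mean value formula \cite{Siegel}, we get
\begin{equation}\label{eq:g}
\|g\|_\infty\ll1+R^2,\qquad\int g\,dm_X\ll R^2+M^{-3}.
\end{equation}
At $z=a(T)u(x)$, the vectors $\bv$ are $(T(qx-p)/Q,\,q/Q)$. Together with \eqref{eq:tails}, this gives
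\begin{equation}\label{eq:dani}
\begin{split}
R^2|\cN_T(\varphi)|&\le2\Big\|\int f(a(T)u(x))\,d\mu_w(x)\Big\|,\\
\int g(a(T)u(x))\,d\mu_w(x)&\ll R^2(\cN_T^*+1)+M^{-3}.
\end{split}
\end{equation}

Now use the notation of Section~\ref{s:sep}, in which $\rho=r/M^2=M/T$. The measure $\mu_w$ is a convex combination of the $\mu_\omega$, $\omega\in\Omega$, with weights $\asymp M^{-2\delta}$. Let $\nu_\omega$ be the image of $\mu_\omega$ under $x\mapsto(x-x_\omega)/\rho$. Then
\[
\int f(a(T)u(x))\,d\mu_\omega(x)=\int f(a(M)u(y)z_\omega)\,d\nu_\omega(y),
\]
and similarly for $g$. The measures $\nu_\omega$ satisfy the hypothesis of Proposition~\ref{p:large} with a uniform constant. Moreover, $\nu_\omega$ depends only on $\rho_\omega$. This ratio takes $(\log M)^{O(1)}$ values, since $\omega$ extends $w$ by $O(\log M)$ letters.

Let $D_0:=M^{2\delta-8\varepsilon}$. For $D=1,2,4,\dots$ not exceeding $D_0$, let $\Omega'(D)$ be the set of words in $\Omega(D)$ that lie in none of the preceding sets $\Omega(1),\dots,\Omega(D/2)$. By Proposition~\ref{p:sep},
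\[
\#\Omega'(D)\ll D^{-\delta/2}(\log M)\#\Omega.
\]
Split $\Omega'(D)$ according to the value of $\rho_\omega$, and apply Proposition~\ref{p:large} to each part with $B=(D_0/D)^{1/3}$. The words in no $\Omega'(D)$ have total weight $\ll\mu_w(\cX(r,M))+D_0^{-\delta/2}\log M$, and for them we use $\|f\|\le\|g\|_\infty$. Adding up, we obtain
\begin{align*}
\Big\|\int f(a(T)u(x))\,d\mu_w\Big\|\ll{}&M^{-\kappa}\int g(a(T)u(x))\,d\mu_w+M^{-\varepsilon/2}\int g\,dm_X\\
&+\big(M^{3\varepsilon}D_0^{-\delta/3}+\mu_w(\cX(r,M))\big)\|g\|_\infty.
\end{align*}
By the choice of $\varepsilon$, we have $M^{3\varepsilon}D_0^{-\delta/3}\le M^{6\varepsilon-2\delta^2/3}=(rT)^{-\sigma}$. Insert \eqref{eq:g} and \eqref{eq:dani}, and divide by $R^2=Q^2/T$. The lemma follows with a smaller $\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:count}}

Fix a real Schwartz function $\varphi^+\ge\one_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. Put $\varphi^-(x):=(1-x^2/C_2^2)\varphi^+(x)$, where $C_2\ge1$ is so large that $\int\varphi^->0$. The Fourier transform of $\varphi^-$ is also supported in $[-1,1]$, and $\varphi^-\le\|\varphi^+\|_\infty\one_{(-C_2,C_2)}$.

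Let $\beta$ be a smooth even real function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\varphi=\varphi^\pm$ and $j\ge0$, define $\varphi_j$ and $\chi_j$ by
\[
\widehat{\varphi_j}(\xi)=\widehat\varphi(2^{-j}\xi)\big(\beta(\xi)-\beta(2\xi)\big),\qquad
\widehat{\chi_j}(\xi)=\widehat\varphi(2^{-j}\xi)\beta(\xi).
\]
These functions form a bounded set of real Schwartz functions, and Lemma~\ref{l:band} applies to the $\varphi_j$. For every $T'>0$ and $J\ge1$, telescoping gives
\begin{equation}\label{eq:LP}
\cN_{T'}(\varphi)=\sum_{j=0}^{J-1}\cN_{T'/2^j}(\varphi_j)+\cN_{T'/2^J}(\chi_J).
\end{equation}

We begin with the upper bound. Let $Q^2\le T'\le T$, take $\varphi=\varphi^+$, and let $J$ be minimal with $T'/2^J<Q^2$. The last term in \eqref{eq:LP} is $O(1)$ by \eqref{eq:tails}. Apply Lemma~\ref{l:band} to the other terms, sum the geometric series, and take the supremum over $T'$. This gives
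\[
\cN_T^*\ll1+(rQ^2)^{-\kappa}\cN_T^*+\frac T{Q^2}\Big((rT)^{-\sigma}+\mu_w\big(\cX(r,(rQ^2)^{1/3})\big)\Big).
\]
If $rQ^2$ exceeds a suitable constant, the second term can be absorbed, and
\begin{equation}\label{eq:Nstar}
\cN_T^*\ll1+\frac T{Q^2}\Big((rT)^{-\sigma}+\mu_w\big(\cX(r,(rQ^2)^{1/3})\big)\Big).
\end{equation}
Choosing $\vartheta=1$ on $[1,2]$, we obtain \eqref{eq:upper}. If instead $rQ^2\ll1$, then Lemma~\ref{l:trivial} gives $\mu_w(A(Q,T))\ll(rT)^{-\delta}$, which also implies \eqref{eq:upper}.

Now fix $w$, assume that $T/Q^2\le T^{\sigma'}$, and let $Q\to\infty$. By \eqref{eq:X}, we have $\mu_w(\cX(r,Z))\ll_wZ^{-\delta}$. Since $Q^2\ge T^{7/9}$, we also have $Q^{-2\delta/3}\le T^{-\sigma}$. So the last two terms in \eqref{eq:upper} are $o(Q^2/T)$, which proves the upper bound in \eqref{eq:sharp}.

For the lower bound, take $\vartheta$ supported in $(1,2)$. The balls forming $A(Q,T)$ have bounded overlap, so it suffices to show that $\cN_{C_2T}(\varphi^-)\gg1$. Apply \eqref{eq:LP} with $\varphi=\varphi^-$ and $T'=C_2T$, choosing $J$ so that $T_0:=C_2T/2^J\asymp Q^{1/3}$. By \eqref{eq:Nstar} and the preceding paragraph, $\cN^*_{C_2T}\ll1$. Lemma~\ref{l:band} therefore bounds the sum over $j<J$ by
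\[
O_w\big(T_0^{-\kappa}+T_0^{-\sigma}+T^{1-\sigma}Q^{-2}\big)=o(1).
\]
For the last term, Poisson summation gives
\[
\sum_{p:\,(p,q)=1}\chi_J\big(T_0(x-p/q)\big)=\frac1{T_0}\sum_{n\in\Z}\widehat{\chi_J}(2\pi n/T_0)\,c_q(n)e^{2\pi inx},
\]
where $c_q(n)$ is the Ramanujan sum. Here $c_q(0)$ is Euler's totient function, and $|c_q(n)|\le|n|$ for $n\ne0$. Hence
\[
\cN_{T_0}(\chi_J)=\Big(\int\varphi^-\Big)\frac1{Q^2}\sum_q\vartheta(q/Q)^kc_q(0)+O(T_0^2/Q)\gg1,
\]
with a constant independent of $w$. This proves \eqref{eq:sharp}.\qed

\section{Proof of Theorems~\ref{t:main} and~\ref{t:jarnik}}\label{s:proof}

Let $0<\alpha<2\delta^2/9$ and $s:=\delta-\alpha$. Fix $\sigma'$ and $\sigma$ with
\[
\alpha<\sigma'<\sigma<\min\{2\delta^2/9,\ 9\alpha/8\}.
\]
We first remove from $A(Q,T)$ the branches on which it may be too concentrated.

\begin{proposition}\label{p:prune}
Let $Q$ be large and suppose that
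\begin{equation}\label{eq:range}
T^\alpha\le T/Q^2\le T^{\sigma'}.
\end{equation}
There is a Borel set $A'\subset A(Q,T)$, with $\mu(A(Q,T)\setminus A')=o(Q^2/T)$ as $Q\to\infty$, such that every interval $U$ of length $r$ satisfies
\begin{equation}\label{eq:frostman}
\mu(U\cap A')\ll r^\delta\Big(\frac{Q^2}T+\min\{1,(rT)^{-\sigma}\}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Put $r_0:=T^{8\delta/9-1}$ and $\cX:=\cX(Q^{-2},T^{2\delta/9})$. Consider the $O(\log T)$ scales $\rho=2^{-j}|K|\ge r_0$, $j\ge0$. Since $\sigma'<2\delta/9$, every $w\in\cC(\rho)$ has $|K_w|Q^2\ge T^{2\delta/3}$ when $Q$ is large. So \eqref{eq:upper} gives
\[
\mu_w(A(Q,T))\ll Q^2/T+(\rho T)^{-\sigma}+\mu_w(\cX).
\]
Call $w\in\cC(\rho)$ \emph{bad} if the third term exceeds the sum of the first two. Let $A'$ be obtained from $A(Q,T)$ by deleting all bad branches at all these scales. A bad word satisfies $\mu(K_w\cap A(Q,T))\ll\mu(K_w\cap\cX)$. Hence, by \eqref{eq:X},
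\[
\mu(A(Q,T)\setminus A')\ll\mu(\cX)\log T\ll T^{-2\delta^2/9}(\log T)^2=o(Q^2/T).
\]
We verify \eqref{eq:frostman} in three cases.

\medskip\noindent
\textbf{Case I}: $r\ge r_0$. If $r\le|K|$, choose a scale $\rho\in[r,2r)$. The interval $U$ meets $O(1)$ branches from $\cC(\rho)$, and only those that are not bad can meet $A'$. This gives \eqref{eq:frostman}. If $r>|K|$, the same argument with $\rho=|K|$ gives $\mu(A')\ll Q^2/T$, which suffices.

\medskip\noindent
\textbf{Case II}: $Q^{-2}\le r<r_0$. We use Lemma~\ref{l:trivial}, noting that
\[
(Q^2/T)^\delta\le T^{-\alpha\delta}=(r_0T)^{-9\alpha/8}\le(rT)^{-\sigma}.
\]

\medskip\noindent
\textbf{Case III}: $r<Q^{-2}$. Now $U$ meets $O(1)$ of the balls forming $A(Q,T)$. So $\mu(U\cap A')\ll\min\{r,1/T\}^\delta$, which is enough because $\sigma<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:jarnik}]
Put $Q_n:=2^n$. Since $\psi$ is monotonic, the series in the theorem converges if and only if
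\begin{equation}\label{eq:series}
\sum_nQ_n^2\big(\psi(Q_n)/Q_n\big)^{1-\alpha}
\end{equation}
does. In each case below we choose a sequence $T_n$ and put $a_n:=Q_n^2T_n^{\alpha-1}$. Then $T_n/Q_n^2=T_n^\alpha/a_n$. So $(Q_n,T_n)$ satisfies \eqref{eq:range} whenever $n$ is large and $n^{-2}\le a_n\le1$.

Suppose first that \eqref{eq:series} converges. Take
\[
T_n:=\min\big\{Q_n/\psi(Q_n),\ (nQ_n)^{2/(1-\alpha)}\big\}.
\]
Then $a_n\ge n^{-2}$ and $\sum a_n<\infty$. By the monotonicity of $\psi$, reducing a solution of $|qx-p|<\psi(q)$ to lowest terms gives another solution. Hence every irrational point of $W(\psi)$ lies in $A(Q_n,T_n)$ for infinitely many $n$.

If $B(p/q,1/T_n)$ meets $K$, then $\mu(B(p/q,2/T_n))\gg T_n^{-\delta}$. Apply \eqref{eq:sharp} to $A(Q_n,T_n/2)$, with $w$ the empty word. It shows that $O(Q_n^2T_n^{\delta-1})$ of the balls forming $A(Q_n,T_n)$ meet $K$. The $s$-th powers of their diameters add up to $O(a_n)$. Therefore $\cH^s(K\cap W(\psi))=0$.

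Suppose next that \eqref{eq:series} diverges. Take
\[
T_n:=\max\big\{Q_{n+1}/\psi(Q_{n+1}),\ Q_n^{2/(1-\alpha)}\big\}.
\]
Then $a_n\le1$, $\sum a_n=\infty$ and $T_{n+1}\ge2T_n$. The open sets $E_N:=\bigcup_{n\ge N}A(Q_n,T_n)$ satisfy $\limsup E_N\subset W(\psi)$.

Fix $N$ and a ball $B$ centered on $K$. Choose a branch $K_w\subset B$ with $\mu(K_w)\gg\mu(B)$. The terms with $a_n<n^{-2}$ have a finite sum. So there is a finite set $\mathcal I$ of indices $n\ge N$, all as large as we please, with $a_n\ge n^{-2}$ and
\[
1\le\sum_{n\in\mathcal I}a_n\le2.
\]
Let $A_n'$ be the set given by Proposition~\ref{p:prune} for $(Q_n,T_n)$, and define
\[
\lambda:=\sum_{n\in\mathcal I}T_n^\alpha\,\mu|_{K_w\cap A_n'}.
\]
This measure is carried by $K\cap B\cap E_N$. If the indices are large enough in terms of $w$, then \eqref{eq:sharp} and Proposition~\ref{p:prune} give $\mu(K_w\cap A_n')\asymp\mu(K_w)Q_n^2/T_n$. Hence $\lambda(\R)\asymp\mu(K_w)$. For an interval $U$ of length $r\le1$, \eqref{eq:frostman} gives
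\[
\lambda(U)\ll r^\delta\sum_{n\in\mathcal I}a_n+r^s\sum_{n\in\mathcal I}\min\big\{(rT_n)^\alpha,(rT_n)^{\alpha-\sigma}\big\}\ll r^s,
\]
since $0<\alpha<\sigma$ and $T_{n+1}\ge2T_n$. For $r>1$ the same bound follows from $\lambda(\R)\ll1$. We conclude that
\[
\cH^s_\infty(K\cap B\cap E_N)\gg\mu(B),
\]
uniformly in $B$ and $N$. Theorem~\ref{t:MTP} now gives $\cH^s(K\cap W(\psi))=\cH^s(K)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\alpha_0:=(\tau-1)/(\tau+1)$, so that $s(\tau)=\delta-\alpha_0$. The hypothesis on $\tau$ says exactly that $0<\alpha_0<2\delta^2/9$. For $\psi(q)=q^{-\tau}$, the series in Theorem~\ref{t:jarnik} diverges when $\alpha=\alpha_0$ and converges when $\alpha<\alpha_0$. This proves both assertions about $K\cap W(\tau)$.

Theorem~\ref{t:jarnik} also gives $\cH^{s(\tau)}(K\cap W(\tau+1/j))=0$ for every $j\in\N$. Removing these sets from $K\cap W(\tau)$ leaves a set of infinite $\cH^{s(\tau)}$-measure whose points have irrationality exponent exactly $1+\tau$. Conversely, every number with this exponent lies in $W(\tau')$ for all $\tau'<\tau$. Letting $\tau'\uparrow\tau$ gives the matching upper bound for the dimension.
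\end{proof}

\end{document}
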